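\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\JJ}{\mathbb{J}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Vertex operators and the edge of random partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
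We find the limiting law of the longest rows under the Nekrasov--Okounkov and cylindric Plancherel measures, for every Jack parameter, in the regime where Gumbel statistics give way to Tracy--Widom statistics. In particular we construct a finite temperature Airy$_\beta$ process for all $\beta>0$. A \emph{vertex operator} of Carlsson and Okounkov reduces the problem to Jack measures with a random Gaussian specialization, which we analyze with the Lax operator of Nazarov and Sklyanin.
\end{abstract}

\section{Introduction}

Fix $\alpha>0$, and put $\beta=2/\alpha$ and $\gamma=(\alpha-1)/2$. Given a partition $\la$ and a real number $m\geq1$, set
\[
\mathcal{H}_\la(m):=\prod_{s\in\la}\frac{h(s)^2+m^2}{h(s)^2-\gamma^2},
\qquad h(s):=\alpha a(s)+l(s)+\gamma+1,
\]
where $a(s)$ and $l(s)$ are the arm and leg of the cell $s$. For $0<T<1$, the \emph{Nekrasov--Okounkov measure} is the probability measure on all partitions with
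\begin{equation}\label{NO}
\PP(\la)\propto T^{|\la|}\,\mathcal{H}_\la(m).
\end{equation}
For $\alpha=1$ it was studied in~\cite{NO}, and its bulk correlations were found by Borodin~\cite{Bor}. A close relative is the \emph{cylindric Plancherel measure}
\begin{equation}\label{CP}
\PP(\la)\propto\sum_\mu T^{|\mu|}P_{\la/\mu}\,Q_{\la/\mu},\qquad 0\leq T<1,
\end{equation}
where the skew Jack functions are evaluated at $p_1=(1-T)N$ and $p_2=p_3=\cdots=0$, for a real parameter $N>0$.

Both measures deform the weight $T^{|\la|}$, under which $\la_1$ has Gumbel fluctuations~\cite{EL}. At $T=0$, on the other hand, \eqref{CP} is the Poissonized Jack--Plancherel measure. For $\beta\geq1$ its longest rows converge to the Airy$_\beta$ process of~\cite{RRV}, by a theorem of Guionnet and Huang~\cite{GH}; see~\cite{Xu,HXX} for recent dynamical results.

The problem we consider is to describe the edge between these two behaviors. For \eqref{CP} with $\beta=2$ it was solved by Betea and Bouttier~\cite{BB}, who obtained Johansson's finite temperature Airy process~\cite{Joh}. The corresponding line ensemble is constructed in~\cite{DSYZ}. These works rest on determinantal formulas, which are not available for general $\beta$. Koshida~\cite{Kos} gave moment formulas for the Macdonald analogue of \eqref{CP}, but as far as we know the crossover has remained open for $\beta\neq2$. We establish it for all $\beta$, for both measures. Convergence of random sequences always means convergence of finite dimensional distributions.

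\begin{theorem}\label{thmCP}
Let $\la$ have the law \eqref{CP}, with $N\to\infty$ and $N^{1/3}\log(1/T)\to\tau\in(0,\infty]$. Then the numbers $N^{-1/3}(\alpha\la_i-2N)$ converge to a random sequence $\fa^\tau_1\geq\fa^\tau_2\geq\cdots$, whose law depends only on $\alpha$ and $\tau$. We have $\fa^\tau\to\fa^\infty$ as $\tau\to\infty$. As $c\to0$,
\begin{equation}\label{clt}
c^{1/4}\Big(\sum_i e^{c\fa_i^\tau}-\frac{1}{2\sqrt\pi\,c^{3/2}}\Big)
\end{equation}
tends in law to a centered Gaussian of variance $\alpha/(\tau\sqrt{8\pi})$. In particular, distinct values of $\tau$ give distinct processes.
\end{theorem}

By the results quoted above, $\fa^\infty$ is the Airy$_\beta$ process when $\beta\geq1$, and $\fa^\tau$ is Johansson's process when $\beta=2$. The hook measure has a different crossover.

\begin{theorem}\label{thmNO}
Let $\la$ have the law \eqref{NO}, with $T=e^{-\ep}$, $\ep\to0$ and $m\ep\to\kappa\in(0,\infty)$. Then the numbers
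\begin{equation}\label{center}
\alpha\ep\la_i-\pi m-\Big(\alpha-1-\frac{m\ep}{2\pi}\Big)\log\frac1\ep
\end{equation}
converge to a random sequence $\fn_1>\fn_2>\cdots$, whose law depends only on $\alpha$ and $\kappa$. It has the following properties.
\begin{enumerate}
\item As $c\to0$, we have $c^2\sum_ie^{c\fn_i}\to1/(2\pi\kappa)$ in probability.
\item Let $\Phi(x)=(x^2/(x^2+\kappa^2))^{\beta/2}$. Given $\fn_{k+1},\fn_{k+2},\ldots$, the first $k$ points have a density on $x_1>\cdots>x_k>\fn_{k+1}$ proportional to
\[
\prod_{i\leq k}e^{-\beta x_i/2}\prod_{i<j\leq k}\Phi(x_i-x_j)
\prod_{i\leq k<j}\frac{\Phi(x_i-\fn_j)}{\Phi(1+\fn_{k+1}-\fn_j)}.
\]
\item Let $u_0=(1+2\log2\pi)/2\pi$. As $\kappa\to\infty$, the sequence $(\pi\kappa)^{-1/3}(\fn_i+\kappa u_0)$ converges to $\fa^\infty$. As $\kappa\to0$, the variables $i(\fn_i-\fn_{i+1})/\alpha$ converge to independent standard exponentials.
\end{enumerate}
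\end{theorem}

The limiting gaps as $\kappa\to0$ are those of a Poisson process of intensity $e^{-x/\alpha}dx$. That statement comes from the following more elementary result.

\begin{theorem}\label{thmG}
Let $\la$ have the law \eqref{NO}, with $T=e^{-\ep}$ and $m\ep\to0$. Then the variables $i\ep(\la_i-\la_{i+1})$ converge to independent standard exponentials. If moreover $m\ep\log(1/\ep)\to0$, then
\[
\PP\Big(\ep\la_1\leq x+\log\frac H\ep\Big)\to e^{-e^{-x}},\qquad
H:=\frac{\Gamma(1/\alpha)}{|\Gamma((\gamma+1+\ii m)/\alpha)|^2}.
\]
\end{theorem}

\begin{remark}
Part 1 of Theorem~\ref{thmNO} shows that $\fn$ is not an affine image of any $\fa^\tau$. We have not found this limit in the literature even for $\beta=2$. Our description of the limit laws is by convergent series for their Laplace transforms, conditionally on a Gaussian field, and not by a closed distribution function. We also do not determine the centering of $\la_1$ when $m\ep\to0$ but $m\ep\log(1/\ep)\not\to0$.
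\end{remark}

The first step, Theorem~\ref{mix}, writes both measures as Gaussian averages of ordinary Jack measures. For \eqref{NO} this depends on the vertex operator of Carlsson and Okounkov~\cite{CO}, whose diagonal entries in the Jack basis are the products $\mathcal H_\la(m)$. It turns a hook sum, weighted by the eigenvalues of a diagonal operator, into a trace on Fock space. Carlsson and Rodriguez Villegas~\cite{CV} used this technique, with the Macdonald version of the operator~\cite{CNO}, to evaluate such sums in closed form.

The second step, Theorem~\ref{edge}, is an edge limit for Jack measures whose rescaled symbol converges to a general analytic function. We need this generality because our limiting symbols are random, and for \eqref{NO} they are linear at one end and exponential at the other. The use of the Lax operator of~\cite{NS} together with Toeplitz operators is due to Moll~\cite{Mol}, who obtained global asymptotics of Jack measures in this way. For the description of Airy$_\beta$ limits by Laplace transforms, see~\cite{GXZ,Xu}.

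\section{Preliminaries on partitions and symmetric functions}

We follow the conventions of~\cite{Mac}. Constants denoted by $C$ may depend on $\alpha$, and may change from line to line.

\subsection{Partitions}

The arm and leg of $s=(i,j)\in\la$ are $a(s)=\la_i-j$ and $l(s)=\la_j'-i$, where $\la'$ is the conjugate partition. We think of row $i$ as a particle at $\alpha\la_i-i$. The distance between rows $i\leq j$ is then
\[
r_{ij}=\alpha(\la_i-\la_j)+j-i.
\]
For any $n$ at least the length of $\la$, let
\begin{equation}\label{Gla}
G_\la(\zeta)=\frac1{\zeta+n}\prod_{i=1}^n\frac{\zeta-\alpha\la_i+i}{\zeta-\alpha\la_i+i-1}.
\end{equation}
This does not depend on $n$. Its zeros and poles interlace, so it is the Stieltjes transform $\int d\nu(x)/(\zeta-x)$ of a probability measure, Kerov's transition measure~\cite{Ker}.

\subsection{Symmetric functions}

Let $\cF$ be the completion of the complex symmetric functions for the Hermitian product $\langle p_\la,p_\mu\rangle=\delta_{\la\mu}z_\la\alpha^{l(\la)}$, linear in the second argument. The adjoint of multiplication by $p_k$ is $p_k^*=\alpha k\,\partial/\partial p_k$. If $d$ is the degree operator, then
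\begin{equation}\label{deg}
\sum_kp_kp_k^*=\alpha d.
\end{equation}
The normalized Jack functions $j_\la=P_\la/\|P_\la\|$ form an orthonormal basis, and have real coefficients.

For a complex sequence $v=(v_1,v_2,\ldots)$, let $f(v)$ be the value of $f$ at $p_k=v_k$. Let $\Gamma_-(v)$ be multiplication by $\exp(\sum v_kp_k/\alpha k)$. Its adjoint $\Gamma_+(v)$ is the substitution $p_k\mapsto p_k+\bar v_k$.

Now suppose that $v$ decays exponentially, and put $|v|^2=\sum|v_k|^2/\alpha k$. The Weyl operator $D_v=e^{-|v|^2/2}\Gamma_-(v)\Gamma_+(-v)$ is unitary, and
\begin{equation}\label{weyl}
D_v^*p_k^*D_v=p_k^*+v_k.
\end{equation}
The \emph{Jack measure} is the probability measure
\[
\JJ_v(\la)=|\langle j_\la,D_v1\rangle|^2=e^{-|v|^2}|j_\la(v)|^2.
\]
By homogeneity, it is unchanged by a rotation $v_k\mapsto e^{\ii k\phi}v_k$.

\section{The vertex operator}

We need the diagonal case of the product formula in~\cite[Corollary 1]{CO}. With our normalizations it reads as follows.

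\begin{theorem}[\cite{CO}]\label{cothm}
Let $w=\gamma-\ii m$. Then $\|\Gamma_+(w,w,\ldots)\,j_\la\|^2=\mathcal H_\la(m)$.
\end{theorem}

As an example, $j_{(2)}$ is proportional to $J=p_1^2+\alpha p_2$, and $\|J\|^2=2\alpha^2(\alpha+1)$. Since $\Gamma_+J=J+2\bar wp_1+\bar w(\bar w+\alpha)$, we get
\[
\|\Gamma_+J\|^2=2\alpha^2(\alpha+1)+4\alpha|w|^2+|w|^2|w+\alpha|^2
=(\alpha+|w|^2)(2\alpha(\alpha+1)+|w|^2),
\]
which is the numerator of $\mathcal H_{(2)}(m)$.

It follows that \eqref{NO} and \eqref{CP} are both of the form
\begin{equation}\label{per}
\PP(\la)\propto\langle j_\la,\Gamma_-(\rho)\,T^d\,\Gamma_+(\rho)j_\la\rangle
=\|T^{d/2}\Gamma_+(\rho)j_\la\|^2.
\end{equation}
For \eqref{NO} we take $\rho_k=wT^{k/2}$, so that $T^{d/2}\Gamma_+(\rho)=\Gamma_+(w,w,\ldots)T^{d/2}$. For \eqref{CP} we take $\rho=((1-T)N,0,0,\ldots)$.

\begin{theorem}\label{mix}
If $\rho$ decays exponentially, the measure \eqref{per} equals $\E\,\JJ_v$, where
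\[
v_k=\frac{\rho_k}{1-T^k}+\sqrt{\frac{\alpha kT^k}{1-T^k}}\;Z_k
\]
and the $Z_k$ are independent standard complex Gaussians.
\end{theorem}

\begin{proof}
The case $T=0$ is clear. Otherwise let $u_k$ be independent centered complex Gaussians with $\E|u_k|^2=\alpha kT^k$. Checking on power sums, we have $\|T^{d/2}f\|^2=\E|f(u)|^2$. The weight \eqref{per} is therefore
\[
\E|j_\la(\rho+u)|^2=\E\big[e^{|\rho+u|^2}\JJ_{\rho+u}(\la)\big].
\]
Now complete the square in each variable. The law of $\rho+u$, multiplied by $e^{|\rho+u|^2}$, is the law of $v$ times the finite constant
\[
\operatorname{Tr}\Gamma_-(\rho)T^d\Gamma_+(\rho)=\prod_{k\geq1}\frac1{1-T^k}\exp\frac{|\rho_k|^2}{\alpha k(1-T^k)}.\qedhere
\]
\end{proof}

In the language of quantum optics, this is Glauber's representation of a displaced thermal state~\cite{Gla}.

\section{Gaudin's gas}

Some information about \eqref{NO} can be read off directly from the hook product, once it is written as a pair interaction. The interaction is a discrete form of the one in Gaudin's model~\cite{Gau}. Throughout this section $T=e^{-\ep}$.

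The function $f(r)=\log\frac{r^2+m^2}{r^2-\gamma^2}$ is positive, decreasing and convex for $r>|\gamma|$. For $r\geq1$ let
\[
\Delta(r)=f(r+\gamma)-f(r+\gamma+1),\qquad \psi(r)=\sum_{n\geq0}\Delta(r+\alpha n).
\]
Both are positive and decreasing. Computing $f'$, we find
\begin{equation}\label{Dbd}
\Delta(r)\leq\frac{Cm^2}{r^3},\qquad \psi(r)\leq\frac{Cm^2}{r^2},\qquad
\Delta(r)\geq\frac1{Cm}\quad\text{if }r\leq m.
\end{equation}
Comparison of the sum with an integral gives
\begin{equation}\label{psiint}
0\leq\psi(r)-\frac1\alpha\int_{r+\gamma}^{r+\gamma+1}f\leq\Delta(r).
\end{equation}

\begin{lemma}\label{rows}
For every $k$ we have
\[
\PP(\la)=\PP\big((\la_{k+1},\la_{k+2},\ldots)\big)\;H^k
\prod_{i\leq k}\exp\Big(-\ep\la_i-\sum_{j>i}\psi(r_{ij})\Big).
\]
\end{lemma}

\begin{proof}
Deleting the first row does not affect the other hooks, so it suffices to treat $k=1$. Put $\la'_t=\infty$ for $t\leq0$, and $f(\infty)=0$. The first row contributes $\sum_{t\leq\la_1}f(\alpha(\la_1-t)+\la_t'+\gamma)$ to $\log\mathcal H_\la$. By Euler's product for the Gamma function, $\log H$ is the same sum with each $\la_t'$ replaced by $1$. The difference is
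\[
\sum_{t\leq\la_1}\sum_{j=2}^{\la_t'}\Delta(\alpha(\la_1-t)+j-1)=\sum_{j\geq2}\psi(r_{1j}),
\]
because $j\leq\la_t'$ is equivalent to $t\leq\la_j$.
\end{proof}

In particular, adding a cell to each of the first $n$ rows multiplies $\PP(\la)$ by
\begin{equation}\label{col}
e^{-n\ep+F_n},\qquad F_n:=\sum_{i\leq n<j}\Delta(r_{ij})\geq0.
\end{equation}

\begin{lemma}\label{virial}
Each value of $\la_n-\la_{n+1}$ has probability at most $n\ep$. Moreover, if $\chi_n=(1+r_{kn}/m)^{-1}$ for a fixed $k$, then for $n\geq k$,
\[
\E\chi_n^2\leq \frac{C_k}n\Big(m\ep+\frac1{n}\Big),\qquad
\E\Big(\sum_{j>n}\chi_j^3\Big)^{2/3}\leq \frac{C_k}{n^{1/3}}\Big(m\ep+\frac1n\Big).
\]
\end{lemma}

\begin{proof}
By \eqref{col}, the probabilities of consecutive values of $\la_n-\la_{n+1}$ have ratio at least $e^{-n\ep}$. They sum to one, which gives the first claim. Also $\E e^{-n\ep+F_n}\leq1$, so $\E F_n\leq n\ep$ by Jensen's inequality.

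The $n'=n-k+1$ particles $k,\ldots,n$ can be split into at most $1/\chi_n$ consecutive groups of diameter at most $m$. A pair $i<j\leq n$ appears in $j-i$ of the sums $F_1,\ldots,F_n$, and $\sum_{i<j}(j-i)=(t^3-t)/6$ within a group of size $t$. By \eqref{Dbd} and convexity,
\[
n'^3\chi_n^2-n'\leq Cm(F_1+\cdots+F_n).
\]
Taking expectations bounds $\E\chi_n^2$. Since $\chi_j$ decreases, we have $(\sum_{j>n}\chi_j^3)^{2/3}\leq\sum_{t\geq0}(2^tn)^{2/3}\chi_{2^tn}^2$, and the last bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmG}]
Write $\kappa=m\ep$, and fix $k$ and $\delta>0$. Condition on the rows after the $k$th, and on the event that the first $k$ gaps $\la_n-\la_{n+1}$ are at least $\delta/\ep$. By Lemma~\ref{virial}, this event has probability $1-O(\delta+\ep)$. On it, \eqref{Dbd} gives for $n\leq k$
\[
\frac{F_n}\ep\leq\frac C\ep\sum_{j>k}\frac{m^2}{(\delta/\ep+r_{k+1,j})^3}
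\leq\frac{C\kappa}{\delta^3}+\frac C\kappa\sum_{j>1/\kappa}\Big(1+\frac{r_{k+1,j}}m\Big)^{-3}.
\]
The right side depends only on the rows we have fixed, and tends to zero in probability by Lemma~\ref{virial}. By \eqref{col}, the conditional law of the rescaled gaps tends to that of independent exponentials of rates $1,\ldots,k$, conditioned to exceed $\delta$. Letting $\delta\to0$ proves the first claim.

For the second, let $n$ be an integer with $\ep n=x+\log(H/\ep)$. By Lemma~\ref{rows},
\begin{equation}\label{ode}
\PP(\la_1=n)=\ep e^{-x}\,\E\big[e^{-Y};\ \la_1\leq n\big],\qquad
Y=\sum_{j\geq1}\psi(\alpha(n-\la_1)+1+r_{1j}).
\end{equation}
In particular $\PP(\la_1=n)\leq\ep e^{-x}$. Hence every subsequential limit $F$ of the distribution functions is continuous, with $F(+\infty)=1$.

When $n-\la_1\geq\delta/\ep$ we have $Y\leq C\sum_jm^2(\delta/\ep+r_{1j})^{-2}$. We bound the terms with $j\leq1/\kappa$ by $\kappa^2/\delta^2$, those with $1/\kappa<j\leq\ep^{-2}$ by Lemma~\ref{virial}, and the others using $r_{1j}\geq j-1$. The sum then has mean $O(\kappa\log(1/\ep))$, which tends to zero. So \eqref{ode} gives $F'=e^{-x}F$, and $F(x)=e^{-e^{-x}}$.
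\end{proof}

\section{The Lax operator}

We now study deterministic Jack measures. Let $\ep\to0$ along a sequence. For each $\ep$ let $v$ be an exponentially decaying sequence, let $E_\ep$ be a real number, and set
\begin{equation}\label{symb}
W_\ep(z)=\ep\sum_{k\geq1}\big(v_ke^{\ii k\ep z}+\bar v_ke^{-\ii k\ep z}\big)-E_\ep.
\end{equation}
We call these symbols \emph{admissible} if there are constants $b\in(0,\frac14)$, $\zeta_0$ and $C_0$ as follows. The $W_\ep$ are holomorphic for $|\Im z|<3b$, they converge there locally uniformly to a function $W$, and in that strip
\begin{equation}\label{adm}
1+|z|+|\zeta_0-W_\ep(z)|\leq C_0\Re(\zeta_0-W_\ep(z))\qquad\text{for }|\Re z|\leq\pi/\ep.
\end{equation}

\begin{theorem}\label{edge}
Let $W_\ep$ be admissible, with $\int_\R e^{cW}dz\geq c^{-1/3}$ for small $c>0$. Let $x_\ep$ be real numbers such that
\begin{equation}\label{xep}
\sigma=\lim\Big(x_\ep-\frac1{2\pi}\int_\R\frac{\log(1+|W_\ep(z)|)}{1+z^2}\,dz\Big)
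\end{equation}
exists and is finite. If $\la$ has the law $\JJ_v$, then the numbers
\[
y_i=\ep(\alpha\la_i-i+1)-E_\ep-2\gamma x_\ep
\]
converge to a random sequence $\mathfrak y_i$ whose law depends only on $\alpha,W,\sigma$. As $c\to0$ we have, in mean square,
\begin{equation}\label{weyllaw}
\sum_ie^{c\mathfrak y_i}=\frac1{2\pi c}\int_\R e^{cW}dz+O\big(c^{-1}\log(1/c)\big).
\end{equation}
If $x_\ep=0$ and $|W_\ep'|^2+z^2\leq C(\zeta_0-W_\ep)$ for real $|z|\leq\pi/\ep$, the error is $O(\log^2(1/c))$.
\end{theorem}

The proof occupies the rest of this section. Two sequences with the same $W$ and $\sigma$ can be interlaced, so the dependence on these data alone follows from convergence. By changing $E_\ep$ we may assume that $\zeta_0=0$. Constants may depend on the sequence, but not on $\ep$.

\subsection{Spectral measures}

Let $\ell^2$ have basis $e_0,e_1,\ldots$, and define $Se_j=e_{j+1}$ and $Xe_j=\ep je_j$. We also write $e_0$ for the map $u\mapsto e_0\otimes u$ from $\cF$ to $\ell^2\otimes\cF$. On the latter space let
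\[
B_+=\ep\sum_{k\geq1}S^kp_k^*,\qquad B_-=B_+^*,\qquad L=B_++B_-+2\gamma X,\qquad K=X+\ep d.
\]
These operators preserve the eigenspaces of $K$, which are finite dimensional. In particular $L$ is essentially self-adjoint on their span. The following is due to Nazarov and Sklyanin; for this form of it see~\cite{MM}.

\begin{theorem}[\cite{NS}]\label{nsthm}
For $\ep=1$ we have $e_0^*(\zeta-L)^{-1}e_0\,j_\la=G_\la(\zeta)\,j_\la$.
\end{theorem}

The $j$th component of $B_+\phi$ is $\ep\sum_{k\leq j}p_k^*\phi_{j-k}$. By Cauchy--Schwarz and \eqref{deg}, on the eigenspace $K=\ep n$ we have
\begin{equation}\label{Bbd}
\|B_\pm\|\leq\sqrt\alpha\,K,\qquad \|B_+e_0\|=\|e_0^*B_-\|=\sqrt{\alpha\ep K}.
\end{equation}

For a function $f=\sum f_ke^{\ii k\ep z}$, define the Toeplitz operator $S_f=\sum_{k\geq0}f_kS^k+\sum_{k>0}f_{-k}S^{*k}$. By \eqref{weyl},
\[
\cL:=D_v^*LD_v-E_\ep-2\gamma x_\ep=S_{W_\ep}+B,\qquad B:=L-2\gamma x_\ep.
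\]
This is an identity of self-adjoint operators. Indeed, it holds on the span of the eigenspaces of $K$, which $D_v$ maps into the domain of $K$, and which is a core for the right side.

Let $u_\la=D_v^*j_\la$, so that $\JJ_v(\la)=|\langle u_\la,1\rangle|^2$. Theorem~\ref{nsthm} says that
\begin{equation}\label{diag}
e_0^*\,\varphi(\cL)\,e_0\,u_\la=\nu(\varphi)\,u_\la
\end{equation}
for every function $\varphi$. Here $\nu$ is the probability measure, depending on $\la$, whose Stieltjes transform is
\begin{equation}\label{G}
G(\zeta)=\frac1{\zeta-y_{n+1}}\prod_{i=1}^n\frac{\zeta-y_i+\ep}{\zeta-y_i}\qquad(n\text{ large}).
\end{equation}

We use the norms $\|\phi\|_t=\|e^{tK}\phi\|$ for $0\leq t\leq b$, with $K=\ep d$ on $\cF$. The norm of an operator \emph{with loss $\delta$} is its norm from $\|\cdot\|_t$ to $\|\cdot\|_{t-\delta}$, maximized over $\delta\leq t\leq b$. Write
\[
[f]=\frac1{2\pi}\int_{-\pi/\ep}^{\pi/\ep}f\,dz,\qquad |f|_2=[\,|f|^2]^{1/2}.
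\]
Conjugation of $S_f$ by $e^{tK}$ replaces $f$ by $f^t(z)=f(z-\ii t)$. Together with \eqref{Bbd}, this gives the following bounds with loss $\delta$:
\begin{equation}\label{blocks}
\begin{gathered}
\|X\|,\ \|B_\pm\|\leq C/\delta,\qquad \|B_+e_0\|,\ \|e_0^*B_-\|\leq C\sqrt{\ep/\delta},\\
\|S_f\|\leq\sup_t\sup_\R|f^t|,\qquad \|S_fe_0\|,\ \|e_0^*S_f\|\leq\sqrt\ep\,\sup_t|f^t|_2.
\end{gathered}
\end{equation}
The second line also holds with loss zero.

\subsection{Factorization}

By \eqref{adm}, the values of $-W_\ep$ lie in a fixed sector of half-angle less than $\pi/2$. We may therefore choose $\vartheta>\pi/2$ so that $|\zeta-W_\ep|\asymp|\zeta|+|W_\ep|$ for $\zeta$ in the closed sector $\Sigma=\{|\arg\zeta|\leq\vartheta\}$. For $\zeta\in\Sigma$ define
\[
\ell(z,\zeta)=\log(\zeta-W_\ep(z))=\sum_k\ell_k(\zeta)e^{\ii k\ep z},\qquad
g=e^{-\ell},\qquad
\omega=-x_\ep-\sum_{k>0}\ep k\,\ell_ke^{\ii k\ep z}.
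\]

\begin{lemma}\label{omega}
For $\zeta\in\Sigma$, $|\Im z|\leq b$ and $|\Re z|\leq\pi/\ep$, we have
\[
|g|\leq\frac C{1+|\zeta|+|z|},\qquad|\omega|\leq C\log(2+|\zeta|+|z|),\qquad
|\partial_\zeta\omega|_2\leq C|\zeta|^{-1/2}.
\]
The functions $g$, $\omega$ and $\partial_\zeta\omega$ converge pointwise as $\ep\to0$.
\end{lemma}

\begin{proof}
The claims about $g$ are immediate, and hold in the whole strip. Taking residues in each Fourier mode gives
\begin{equation}\label{omint}
\omega(z)=\frac1{2\pi}\int_{\Im s=-2b}\Big(\frac{\ell(s,\zeta)}{(s-z)^2}-\frac{\ell(s,0)}{1+s^2}\Big)ds
+\Big(\frac1{2\pi}\int_\R\frac{\ell(s,0)}{1+s^2}\,ds-x_\ep\Big).
\end{equation}
The last term converges by \eqref{xep}, since $\ell(s,0)-\log(1+|W_\ep(s)|)$ is bounded.

We have $\ell(s,\zeta)-\ell(s,0)=O(\log(2+|\zeta|))$, so it remains to treat the first integral at $\zeta=0$. The function $\ell(s,0)$ has bounded imaginary part for $|\Im s|<3b$, and is therefore uniformly Lipschitz for $|\Im s|\leq2b$. Put $R=2|z|+2$. For $|\Re s|>R$ the integrand is $O(R/|s|^2)$. For $|\Re s|\leq R$ we write $\ell(s,0)=\ell(z,0)+O(|s-z|)$ in the first term, and note that $\ell(z,0)=O(R)$ while $\int(s-z)^{-2}ds=O(1/R)$ over this range. The integral is thus $O(\log R)$, and it converges by dominated convergence.

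Finally, $\partial_\zeta\omega$ is the convolution of $g^{2b}$ with a fixed integrable kernel. This gives its convergence, and Young's inequality gives its bound.
\end{proof}

Let $a_+=\exp\sum_{k>0}\ell_ke^{\ii k\ep z}$ and $a_-=e^\ell/a_+$. We have the Wiener--Hopf factorization
\[
R_0(\zeta):=(\zeta-S_{W_\ep})^{-1}=S_{1/a_+}S_{1/a_-}.
\]
The point is that $B_+$ commutes with $S_{1/a_+}$ and $B_-$ commutes with $S_{1/a_-}$. Since also $XS_f-S_fX=S_{-\ii f'}$, we obtain
\begin{equation}\label{K}
\cK(\zeta):=S_{1/a_-}BS_{1/a_+}=S_gB_++B_-S_g+2\gamma(S_gX+S_{g\omega}).
\end{equation}
The factors $a_\pm$ and the number $x_\ep$, which need not have limits, no longer appear separately.

Put $G_0=e^{-\ell_0(0)}>0$ and $\Theta(\zeta)=e^{-\ell_0(\zeta)}/G_0$. On $\Sigma$ we have $|\Theta|\leq C$ and $\Theta'=-\ep[g]\Theta$. As $[g]=O(\log(1/\ep))$, it follows that $\Theta\to1$ pointwise. Since $e_0^*S_{1/a_+}=e_0^*$ and $S_{1/a_-}e_0=e^{-\ell_0}e_0$,
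\begin{equation}\label{words}
e_0^*R_0(BR_0)^ne_0=G_0\,\Theta\;e_0^*\cK^ne_0.
\end{equation}

\subsection{Laplace transforms}

Consider the random measure $\fm=\nu/(\ep G_0)$. By \eqref{diag}, the operator $M(c)=(\ep G_0)^{-1}e_0^*e^{c\cL}e_0$ is diagonal in the basis $u_\la$, with eigenvalues $\fm(e^{cx})$. Define
\begin{equation}\label{Mn}
M_n(c)=\frac1{2\pi\ii\,\ep}\int e^{c\zeta}\,\Theta(\zeta)\,e_0^*\cK(\zeta)^ne_0\,d\zeta,
\end{equation}
where we integrate upwards along the boundary of $\{\zeta\in\Sigma:|\zeta|\geq(n+1)/c\}$. The next estimate follows the classical method of Ovsyannikov, in which the loss is shared among the factors of a product.

\begin{proposition}\label{series}
There are constants $c_0,C_1,D>0$, with $Dc_0\leq b$, such that the following holds for $0<c\leq c_0$ and $Dc\leq\delta\leq b$. With loss $\delta$ we have
\[
\|M_n(c)\|\leq C_1c^{-2}(C_1\eta)^n,\qquad \eta:=c/\delta+c\log(1/c)\leq1/(2C_1).
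\]
Moreover $M(c)u=\sum_nM_n(c)u$ whenever $\|u\|_\delta<\infty$.
\end{proposition}

\begin{proof}
On the contour, Lemma~\ref{omega} gives $|g^t|\leq C/|\zeta|$ and $|g^t|_2\leq C|\zeta|^{-1/2}$. The same bounds hold for $g\omega$ with an extra factor $\log|\zeta|$.

Let $n\geq2$, and allow each factor a loss of $\delta/n$. On the contour we have $n/\delta+\log|\zeta|\leq\eta|\zeta|$. So \eqref{blocks} and \eqref{K} give
\[
\|\cK\|\leq C\eta,\qquad \|\cK e_0\|,\ \|e_0^*\cK\|\leq C\eta\sqrt{\ep|\zeta|}.
\]
The bound follows, because $\int|\zeta e^{c\zeta}\,d\zeta|\leq Ce^nn^2c^{-2}$.

For $n=1$ we have
\begin{equation}\label{n1}
\ep^{-1}e_0^*\cK e_0=\ep^{-1}\big(e_0^*S_gB_+e_0+e_0^*B_-S_ge_0\big)+2\gamma[g\omega].
\end{equation}
The first part has norm at most $C(\delta|\zeta|)^{-1/2}$, and contributes at most $C(c\delta)^{-1/2}\leq Cc^{-2}\eta$. In the scalar part we integrate by parts once, and for $n=0$ we do so twice. The integrands become
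\begin{equation}\label{scalars}
(\Theta[g\omega])'=\Theta\big([g\,\partial_\zeta\omega]-[g^2\omega]-\ep[g][g\omega]\big),\qquad
\Theta''/\ep=\Theta\big([g^2]+\ep[g]^2\big).
\end{equation}
By Cauchy--Schwarz these are $O(|\zeta|^{-1}\log|\zeta|)$ and $O(|\zeta|^{-1})$. They contribute $O(c^{-1}\log(1/c))$ and $O(c^{-2})$, as required. Taking $D$ large and $c_0$ small makes $C_1\eta\leq1/2$.

For the last claim fix $\ep$, and expand $(S_{W_\ep}+B)^ke_0u$ into words. Allowing each letter a loss of $\delta/k$, the norms of the words add up to at most $(Ck/\delta+C_\ep)^k\|u\|_\delta$, where $C$ does not depend on $\ep$. For $D>eC$, the exponential series thus converges absolutely to $e^{c\cL}e_0u$, and may be regrouped. The words with $n$ letters $B$ sum to $\frac1{2\pi\ii}\oint e^{c\zeta}R_0(BR_0)^ne_0u\,d\zeta$, taken over a large circle. In each of our norms, $R_0$ is holomorphic on $\Sigma$ and near infinity. We may therefore deform the circle to the contour of \eqref{Mn}, and apply \eqref{words}.
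\end{proof}

\begin{proposition}\label{moments}
The measures $\fm$ converge in law, for the vague topology, to a random measure $\fm_\infty$. The estimates of Theorem~\ref{edge} hold with $\fm_\infty(e^{cx})$ on the left of \eqref{weyllaw}.
\end{proposition}

\begin{proof}
Let $c_1+\cdots+c_k\leq c_0$ with $c_j>0$. Proposition~\ref{series}, with losses $Dc_j$, gives
\begin{equation}\label{mom}
\E\prod_j\fm(e^{c_jx})=\langle1,M(c_1)\cdots M(c_k)1\rangle\leq C^k\prod_jc_j^{-2}.
\end{equation}
We first show that these numbers converge.

Embed $\ell^2$ in $L^2(\R_+)$ by sending $e_j$ to $\ep^{-1/2}$ times the indicator of $[j\ep,(j+1)\ep)$. Embed $\cF$ in the symmetric Fock space over $L^2(\R_+)$ by letting $p_k/\sqrt{\alpha k}$ create the image of $e_{k-1}$. A vector of $\ell^2\otimes\cF$ is now a sequence of step functions $\phi_n(x;h_1,\ldots,h_n)$. The operator $K$ is multiplication by a function that tends pointwise to $K_0=x+\sum h_i$.

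Call a sequence of operators \emph{convergent} if it preserves norm convergence of those sequences of vectors that are bounded in some $\|\cdot\|_t$ with $t>0$. We claim that the operators in \eqref{blocks} are convergent, once those involving $e_0$ are divided by $\sqrt\ep$.

Let $\mathsf a(h)$ denote annihilation at $h$. Then $B_+\phi$ and $\ep^{-1/2}B_+e_0u$ are the Riemann approximations to
\[
\int_0^x\sqrt{\alpha h}\,\mathsf a(h)\phi(x-h)\,dh,\qquad \sqrt{\alpha x}\,\mathsf a(x)u.
\]
Suppose that $\varphi$ has finitely many components, each continuous with compact support, and let $\varphi_\ep$ be the step function obtained by sampling it. Applied to $\varphi_\ep$, these two operators, their adjoints and $X$ all give convergent sequences, by bounded convergence. For a general sequence $\phi_\ep\to\phi$, the error made in replacing $\phi_\ep$ by $\varphi_\ep$ is at most $C\|(1+K)(\phi_\ep-\varphi_\ep)\|$, by \eqref{Bbd}. As $\|\phi_\ep\|_t$ is bounded, this tends to $C\|(1+K_0)(\phi-\varphi)\|$, which can be made arbitrarily small.

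Next let $f$ be $g$ or $g\omega$, with $\zeta$ fixed. By Lemma~\ref{omega}, $f$ converges boundedly, and its restriction to $[-\pi/\ep,\pi/\ep]$ converges in $L^2(\R)$. The operator $S_f$ is the compression to $\R_+$ of a Fourier multiplier with symbol $f$, so it converges strongly. The vector $\ep^{-1/2}S_fe_0$ converges in $L^2(\R_+)$ to the Fourier transform of $\lim f$. Indeed, it depends contractively on $f$ in the norm $|\cdot|_2$, and the statement is clear for a fixed smooth $f$ of compact support. The same applies to $\ep^{-1/2}e_0^*S_f$. This proves the claim.

Apart from the scalar terms for $n\leq1$, the operator $\ep^{-1}e_0^*\cK^ne_0$ is a finite sum of products of these convergent operators. The scalars \eqref{scalars} converge by Lemma~\ref{omega}. The bounds in Proposition~\ref{series} dominate both the integral over $\zeta$ and the sum over $n$. Hence \eqref{mom} converges. In particular,
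\[
M_0(c)\to\frac1{2\pi\ii\,c^2}\int e^{c\zeta}\int_\R\frac{dz}{2\pi(\zeta-W)^2}\,d\zeta=\frac1{2\pi c}\int_\R e^{cW}dz.
\]

The Laplace transforms of the measures $\E\,\fm^{\otimes k}$ thus converge on an open set. Therefore $\E\,\fm(\varphi)^k$ converges for every continuous $\varphi\geq0$ with compact support. Taking $c_j=c_0/k$ in \eqref{mom} shows that this moment is at most $(C_\varphi k^2)^k$. So Carleman's condition for the Stieltjes moment problem holds, and $\fm(\varphi)$ converges in law for each $\varphi$. This proves that $\fm$ converges. By \eqref{mom} at $c/2$ and $2c$, we also have $\fm(e^{cx})\to\fm_\infty(e^{cx})$ in law for small $c$.

The mean square norm of $\fm(e^{cx})-M_0(c)$ is $\|\sum_{n\geq1}M_n(c)1\|$. Taking $\delta=b$ and applying Fatou's lemma gives \eqref{weyllaw}. The terms with $n\geq2$ contribute only $O(\log^2(1/c))$. Under the last hypothesis of Theorem~\ref{edge}, with primes denoting $z$-derivatives, we have
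\[
|g|_2\leq C|\zeta|^{-3/4},\qquad|g'|_2\leq C|\zeta|^{-5/4},\qquad|\omega|_2\leq|\ell'|_2\leq C|\zeta|^{-1/4}.
\]
The operator \eqref{n1} sends $1$ to $\sum_{k>0}g_kp_k+2\gamma[g\omega]$, and $\|\sum g_kp_k\|^2\leq\alpha|g|_2|g'|_2$. This vector is thus $O(1/|\zeta|)$, so that $\|M_1(c)1\|\leq C$.
\end{proof}

As a check, take $\alpha=1$ and $W=-z^2$. The limit of $\ep^{-1}\langle1,e_0^*\cK^2e_01\rangle$ is
\[
\int_0^\infty\frac{x^2}2\,\frac{e^{-2\sqrt\zeta x}}{4\zeta}\,dx=\frac{\zeta^{-5/2}}{32}.
\]
The series for the mean therefore begins $(1+c^3/12+\cdots)/(2\sqrt\pi c^{3/2})$. This agrees with the Laplace transform $e^{c^3/12}/(2\sqrt\pi c^{3/2})$ of the Airy density.

\subsection{From spectral measures to rows}

It remains to compare $\fm$ with $\sum_i\delta_{y_i}$.

\begin{lemma}\label{local}
Locally uniformly for nonreal $\zeta$, we have $\E|G(\zeta)/G_0-1|\leq C\ep\log^3(1/\ep)$.
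\end{lemma}

\begin{proof}
Here $g,\omega,a_+$ are taken at spectral parameter $0$. Let $\chi=R_0(0)e_01=G_0S_{1/a_+}e_01$. On the real line $|a_+|^{-2}=g/G_0$, so
\[
\|\chi\|^2=\ep G_0[g],\qquad\|K\chi\|^2=\ep G_0\big[g\,|\omega+x_\ep|^2\big].
\]
The mean value of $\omega$ is $-x_\ep$, so $x_\ep=O(\log(1/\ep))$ by Lemma~\ref{omega}. By \eqref{Bbd}, the vector
\[
\phi=(B-\zeta)\chi=e_01-(\zeta-\cL)\chi
\]
then satisfies $\|\phi\|^2\leq C\ep G_0\log^3(1/\ep)$.

By \eqref{diag}, the vectors $(\bar\zeta-\cL)^{-1}e_0u_\la$ are orthogonal, with squared norms $|\Im G(\zeta)/\Im\zeta|$. Their products with $\phi$ are $(G(\zeta)-G_0)\langle u_\la,1\rangle$. Bessel's inequality gives
\[
|\Im\zeta|\;\E\,\frac{|G(\zeta)-G_0|^2}{|\Im G(\zeta)|}\leq\|\phi\|^2.
\]
Since $G_0$ is real we have $|\Im G|\leq|G-G_0|$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{edge}]
By Lemma~\ref{local} and the mean value inequality, the function
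\[
\Xi(\zeta)=\ep^{-1}\big(G/G_0-1-\log(G/G_0)\big)
\]
tends to zero in probability, uniformly near $\pm\ii$. Let $\xi$ be $1/\ep$ times Lebesgue measure on $\bigcup_i[y_i-\ep,y_i]$. By \eqref{G},
\[
\frac{\Xi(\zeta)-\Xi(\zeta')}{\zeta'-\zeta}=\int\frac{d(\fm-\xi)(x)}{(\zeta-x)(\zeta'-x)}.
\]
Put $\varrho=(1+x^2)^{-2}$. Differentiating at $(\ii,-\ii)$, we see that $(\fm-\xi)(\varrho h)\to0$ in probability for every polynomial $h$ in $(x\pm\ii)^{-1}$. By \eqref{mom} we have $\E\,\fm([-R,\infty))\leq CR^2$ for large $R$. So $\fm(\varrho)$ is tight, and hence so is $\xi(\varrho)$. By the Stone--Weierstrass theorem, $\fm-\xi\to0$ vaguely in probability.

It follows that $\xi$, and with it $\sum\delta_{y_i}$, converges in law to $\fm_\infty$. Thus $\fm_\infty$ is a point process. It has finitely many points in each half-line $[x,\infty)$. It has infinitely many points in all, by \eqref{weyllaw} and the hypothesis on $\int e^{cW}$.

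We must still show that $y_1$ does not escape to $+\infty$. Let $\tilde G$ be \eqref{G} with the factor $i=1$ removed. This is the Stieltjes transform of a probability measure on $(-\infty,y_2]$, and $\fm(\{y_1\})=\tilde G(y_1)/G_0$. The inequality $y_1-x\leq|\ii-y_1|\,|\ii-x|$ gives
\[
|\ii-y_1|\,\tilde G(y_1)\geq|\tilde G(\ii)|\geq|G(\ii)|/(1+\ep).
\]
By Lemma~\ref{local}, we have $\fm(e^{c_0x})\geq e^{c_0y_1}/(2|\ii-y_1|)$ with probability tending to one. The left side has bounded mean, so $y_1$ is tight from above. The $y_i$ therefore converge to the ordered points of $\fm_\infty$.
\end{proof}

\section{Proof of the main results, Theorems~\ref{thmCP} and~\ref{thmNO}}

Suppose that $\ep^{-1}\log(1/T)\to\tau\in(0,\infty]$, and let $V_\ep$ be the contribution of the variables $Z_k$ of Theorem~\ref{mix} to the symbol \eqref{symb}. Take a complex white noise $Z$ on $\R_+$, and put $Z_k=\ep^{-1/2}Z([(k-1)\ep,k\ep))$. Define the stationary Gaussian field
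\[
V(z)=\int_0^\infty\sqrt{\frac{\alpha h}{e^{\tau h}-1}}\,\big(e^{\ii hz}\,dZ(h)+e^{-\ii hz}\,d\bar Z(h)\big),
\]
which is zero if $\tau=\infty$.

Let $b=\min(\tau,1)/24$. For $|\Im z|\leq4b$ the second moments of $V_\ep(z)$ and $V(z)$ are uniformly bounded, and $\E|V_\ep(z)-V(z)|^2\to0$. The mean value inequality gives
\[
\|f\|_*^2:=\sup_{|\Im z|\leq3b}\frac{|f(z)|^2}{(1+|z|)^{3/2}}\leq C\int_{|\Im z|\leq4b}\frac{|f(z)|^2}{(1+|z|)^{3/2}}\,d^2z
\]
for holomorphic $f$. Hence $\E\|V\|_*^2<\infty$ and $\E\|V_\ep-V\|_*^2\to0$. Passing to a subsequence, we may assume that $\|V_\ep-V\|_*\to0$ almost surely.

Condition \eqref{adm} survives the addition of functions bounded in $\|\cdot\|_*$, after increasing $\zeta_0$ and $C_0$. We can therefore apply Theorem~\ref{edge} conditionally on $Z$, and then average by Theorem~\ref{mix}. In both cases below $W$ and $\sigma$ are functions of $V$, so the limit does not depend on the subsequence.

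\begin{proof}[Proof of Theorem~\ref{thmCP}]
Take $\ep=N^{-1/3}$ and $E_\ep=2N\ep$. Then
\[
W_\ep(z)=-4\ep^{-2}\sin^2(\ep z/2)+V_\ep(z)\longrightarrow W(z)=-z^2+V(z).
\]
For $|\Re z|\leq\pi/\ep$, the first term differs by $O(1+|z|)$ from a real number that is at most $-4(\Re z)^2/\pi^2$. So the symbols are admissible. We have $\log(1+|W_\ep|)=O(\log(2+|z|))$ on $\R$, so \eqref{xep} holds with $x_\ep=0$. Also $\int e^{cW}dz\sim\sqrt{\pi/c}$. This proves the convergence. Since the value $\tau=\infty$ is allowed, a diagonal argument gives $\fa^\tau\to\fa^\infty$.

As $W_\ep'=O(1+|z|)$, the sharper error term in Theorem~\ref{edge} applies. By stationarity, $\E|e^{cV}-1-cV|=O(c^2)$ uniformly on $\R$. Up to terms that tend to zero in probability, \eqref{clt} is therefore $\frac{c^{1/4}}{2\pi}\int_\R V(z)e^{-cz^2}dz$. This is a centered Gaussian with variance
\[
\frac1{4\pi\sqrt c}\int_\R\frac{\alpha|h|}{e^{\tau|h|}-1}\,e^{-h^2/2c}\,dh\longrightarrow\frac\alpha{\tau\sqrt{8\pi}}.\qedhere
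\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmNO}]
Now $\tau=1$, and the mean of $v_k$ is $w/(2\sinh(k\ep/2))$. Uniformly for $|\Im q|\leq1/8$ and $|\Re q|\leq3\pi/2\ep$, we have
\begin{align*}
\sum_{k\geq1}\frac{\ep\sin k\ep q}{\sinh(k\ep/2)}&=\pi\tanh\pi q-\ep q+O(e^{-1/\ep}),\\
\sum_{k\geq1}\frac{\ep\cos k\ep q}{\sinh(k\ep/2)}&=2\log\frac1\ep-\log\Big(q^2+\frac14\Big)+O\Big(\ep(1+|q|)+\frac1{1+|q|}\Big).
\end{align*}
The first line follows by Poisson summation from $\int_0^\infty\sin(qh)/\sinh(h/2)\,dh=\pi\tanh\pi q$. For the second, we replace $1/\sinh(h/2)$ by $2e^{-h/2}/h$, where $h=k\ep$. The resulting sum is $-\sum_\pm\log(1-e^{-\ep/2\pm\ii\ep q})$. The difference of the two functions is smooth on $[0,\infty)$ and is $O(e^{-h/2})$ together with its derivative. Summation by parts then bounds its contribution by $C/(1+|q|)$.

Let $q_0=\frac1{2\pi}\log\frac1\ep$, rotate $v$ so that $q=q_0+z$, and choose
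\[
E_\ep=\pi m-m\ep q_0+2\gamma\Big(\log\frac1\ep-\log q_0\Big),\qquad x_\ep=\log q_0.
\]
The rotation does not change the law of the $Z_k$. The terms in $\log q_0$ cancel in $E_\ep+2\gamma x_\ep$, which is the centering in \eqref{center}. For $|\Im z|\leq1/8$ and $-\pi\leq\ep\Re z\leq4$, the two expansions give
\[
W_\ep=-m\ep\,U_\ep+Q_\ep+V_\ep,\qquad U_\ep=z+t_\ep(z),\qquad t_\ep(z)=\frac{2\pi}{e^{2\pi z}+\ep}.
\]
Here $Q_\ep=O(\log(2+|z|))$, and $Q_\ep\to0$ locally uniformly. In this region $|\arg t_\ep|\leq\pi/4$ and $-\Re z\leq0.51|t_\ep|$, so
\begin{equation}\label{U}
1+\Re U_\ep\asymp1+|z|+|t_\ep|.
\end{equation}
Hence the symbols are admissible, with limit
\[
W(z)=-\kappa\big(z+2\pi e^{-2\pi z}\big)+V(z).
\]

Let $z_-=\max(-z,0)$. By \eqref{U} and periodicity, on the whole real line
\[
\log(1+|W_\ep(z)|)=2\pi\min(z_-,q_0)+O(\log(2+|z|)).
\]
Since $\int_0^\infty\min(z,q_0)(1+z^2)^{-1}dz=\log q_0+1+o(1)$, dominated convergence gives \eqref{xep}. Finally $\int e^{cW}dz\sim1/(c\kappa)$. Theorem~\ref{edge} now proves the convergence and part 1. The points $\fn_i$ are distinct by the first claim of Lemma~\ref{virial}.

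For part 2, fix the rows after the $k$th. Let $\pi_\ep$ be the weight that Lemma~\ref{rows} gives to the first $k$ rescaled gaps, and let these gaps range over a compact subset of $(0,\infty)^k$. By \eqref{psiint} we have $e^{-\psi(x/\ep)}\to\Phi(x)$, locally uniformly for $x>0$. By \eqref{Dbd}, the rows $j>n$ change the logarithm of a ratio of two values of $\pi_\ep$ by at most
\[
C\sum_{j>n}(1+r_{k+1,j}/m)^{-3}.
\]
Lemma~\ref{virial} shows that this is small in probability for large $n$, uniformly in $\ep$. So the product in part 2 converges, and ratios of values of $\pi_\ep$ tend to its ratios, in law and jointly with the rescaled rows.

Let $|\varphi|\leq\varphi_0$ be nonzero continuous functions of the gaps with compact support. Then
\[
\E[\varphi\mid\la_{k+1},\ldots]=\E[\varphi_0\mid\la_{k+1},\ldots]\;\frac{\sum\varphi\,\pi_\ep}{\sum\varphi_0\,\pi_\ep}.
\]
The fraction is a bounded ratio of Riemann sums. We may thus multiply by a bounded continuous function of finitely many lower points, take expectations, and pass to the limit. This proves part 2.

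The limit $\kappa\to0$ in part 3 follows from Theorem~\ref{thmG} by a diagonal argument. For the same reason, the other limit can be computed in the discrete model, with $m=\kappa/\ep$, $\kappa\to\infty$ and $\kappa\ep\to0$. Put $r=(\pi\kappa)^{-1/3}$ and $z_1=\pi^{-1}\log2\pi$. We apply Theorem~\ref{edge} with $r\ep$ in place of $\ep$ to the symbols
\[
\tilde W(z)=r\big(W_\ep(z_1+rz)+\kappa u_0\big).
\]
For bounded $u$ we have
\[
U_\ep(z_1+u)-u_0=u+\frac{e^{-2\pi u}-1}{2\pi}+O(\ep).
\]
The main term is $\pi u^2+O(u^3)$, and is comparable to $u^2$ for bounded real $u$. So $\tilde W\to-z^2$. Where $|rz|$ is bounded, \eqref{adm} holds as in the proof of Theorem~\ref{thmCP}. Where $|rz|$ exceeds a large constant, it follows from \eqref{U}. The same two estimates give
\[
\log(1+|\tilde W(z)|)=2\pi\min(rz_-,q_0)+O(\log(2+|z|))
\]
on $\R$, and we have $\int_0^\infty\min(rz,q_0)(1+z^2)^{-1}dz=r\log q_0+o(1)$. Hence \eqref{xep} holds for $rx_\ep$, with the same $W$ and $\sigma$ as in Theorem~\ref{thmCP} at $\tau=\infty$. The limit is therefore $\fa^\infty$.
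\end{proof}

\end{document}
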